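# Sharp $L^p$ multiplier theorems for Grushin operators, and the failure of the Euclidean Bochner–Riesz exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=-\Delta_x-|x|^2\Delta_y$ on $\mathbb R^{d_1}\times\mathbb R^{d_2}$, and put $d=d_1+d_2$, $\theta=|1/p-1/2|$. We show that an $L^p$ multiplier theorem for $L$ requires at least $\max\{d\theta,\ (d_1/3+d_2)\theta+1/3\}$ derivatives in $L^2$. The second condition is new, and shows that the Euclidean exponent $d\theta$ is wrong when $\theta<1/(2d_1)$. We prove that any greater regularity suffices in a range of $p$ that is strictly larger, for all $d_1,d_2$, than the range in which sharp results were known. This is the full Stein–Tomas range of $\mathbb R^d$ if $d_1=1$ or $d_1\ge 3d_2-1$. For $d_1=2$ it is the exact range in which the threshold is $d\theta$.

## 1. Introduction

Fix $0\neq\psi_0\in C_c^\infty(0,\infty)$ and put $\|F\|_{MW_2^s}=\sup_{t>0}\|\psi_0F(t\,\cdot)\|_{W_2^s}$. For $s,\kappa\ge0$ consider the statements

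$$\|F(L)\|_{p\to p}\le C\|F\|_{MW_2^s}\quad\text{for all bounded Borel }F,\tag{M}$$

$$\sup_{t>0}\|(1-tL)_+^\kappa\|_{p\to p}<\infty.\tag{BR}$$

### Known results

Let $D=\max\{d,2d_2\}$. Martini and Sikora [MS] proved (M) for all $1<p<\infty$, and weak type $(1,1)$, when $s>D/2$. Martini and Müller [MM] lowered this to $s>d/2$, which is optimal among conditions independent of $p$.

For a given $p$, Chen and Ouhabaz [CO] obtained $s>D\theta$ and $\kappa>D\theta-\frac12$ in the range

$$\theta\ge 1/\min\{d_1,\ d_2+1\}.\tag{1.1}$$

Niedorf [N] improved this to $s>d\theta$ and $\kappa>d\theta-\frac12$ in the same range. To my knowledge this is the best previous result. The range (1.1) contains no $p\in(1,\infty)$ if $d_1\le2$ or $d_2=1$.

The condition $s\ge d\theta$ is necessary [MMN], and the Euclidean exponent has been regarded as the conjectural one (see [MoS]). For the related problem on the Heisenberg group, Müller, Niedorf, Seeger and Stovall [MNSS] recently obtained the Euclidean exponent in a nontrivial range of $p$.

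### New results

Define

$$s_*(\theta)=\max\Big\{d\theta,\ \Big(\frac{d_1}3+d_2\Big)\theta+\frac13\Big\},\qquad 
N=\begin{cases}d+1,&d_1=1,\\ \min\{d+1,\ \lfloor 4(d_1+1)/3\rfloor\},&d_1\ge2.\end{cases}$$

The second entry of the maximum exceeds the first exactly when $\theta<1/(2d_1)$.

**Theorem 1.** *Let $1\le p\le\infty$ and $\theta\ge1/N$. Then* (BR) *holds for $\kappa>s_*(\theta)-\frac12$. If $1<p<\infty$, then* (M) *holds for $s>s_*(\theta)$.*

**Theorem 2.** *For all $d_1,d_2\ge1$ and $1\le p\le\infty$,* (M) *implies $s\ge s_*(\theta)$, and* (BR) *implies $\kappa\ge s_*(\theta)-\frac12$.*

Thus the exponents in Theorem 1 are sharp. Since $N\ge d_1+2$, its range is always strictly larger than (1.1). The table compares the ranges of $p\le 2$ in which the sharp exponent is known.

| $(d_1,d_2)$ | previously | Theorem 1 | sharp threshold for $s$ |
|---|---|---|---|
| $(1,d_2)$ | $p=1$ | $p\le\frac{2(d+1)}{d+3}$ | $(d_2+\frac13)\theta+\frac13$ |
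| $(2,d_2)$ | $p=1$ | $p\le\frac43$ | $d\theta$ |
| $(d_1,1)$, $d_1\ge2$ | $p=1$ | $p\le\frac{2(d+1)}{d+3}$ | $d\theta$ |
| $(3,d_2)$, $d_2\ge2$ | $p\le\frac65$ | $p\le\frac{10}7$ | $d\theta$ |
| $(5,2)$ | $p\le\frac65$ | $p\le\frac85$ | $d\theta$ |

For $d_1=1$ the threshold exceeds $d\theta$ for every $1<p<\infty$. For $d_1=2$ it equals $d\theta$ if and only if $p\le4/3$ or $p\ge4$.

We do not treat the endpoint $s=s_*(\theta)$, and the sharp exponent for $\theta<1/N$ remains open. Reaching $\theta=1/(2d_1)$ in all dimensions would prove the restriction conjecture, by the next theorem and the $\varepsilon$-removal lemma of [T].

**Theorem 3.** *Let $d_1\ge2$ and $1\le p\le 2d_1/(d_1+1)$. If* (BR) *holds for all $\kappa>d\theta-\frac12$, then $\|\hat\phi\|_{L^p(S^{d_1-1})}\le C_\varepsilon R^\varepsilon\|\phi\|_p$ for all $\varepsilon>0$, $R\ge1$ and $\phi$ supported in $B(0,R)\subset\mathbb R^{d_1}$.*

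The number $\lfloor4(d_1+1)/3\rfloor$ corresponds to the Bourgain–Guth restriction range in $\mathbb R^{d_1}$.

### Method

As in [MM, N], we decompose dyadically in $|D_y|$. Unlike [CO, N], we do not use the Stein–Tomas theorem in $y$. We combine a local energy bound with rescaled estimates on dyadic regions, in the spirit of [KT], using Sogge's theorem in all $d$ variables. For $d_1\ge2$ we add the broad–narrow argument of [BG, G2] in the $x$ variable only. Its multilinear input comes from a conserved current.

The counterexample is a beam that stays coherent while crossing $\{x=0\}$. A different counterexample to a conjectured Bochner–Riesz exponent, for Hermite expansions, is due to Lee and Ryu [LR].

## 2. Preliminaries

Write $n=d_1$, $D_x=-i\nabla_x$ and $T=|D_y|$. The Fourier transform in $y$ turns $L$ into $H_\eta=-\Delta_x+|\eta|^2|x|^2$. This operator has the orthonormal eigenbasis
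$$h_\ell^\eta(x)=|\eta|^{n/4}\prod_jh_{\ell_j}(|\eta|^{1/2}x_j),\qquad \ell\in\mathbb N^n,$$
with eigenvalues $(2|\ell|+n)|\eta|$, where the $h_i$ are the Hermite functions. In particular $T\le L$. By homogeneity, $\|F(tL)\|_{p\to p}$ does not depend on $t$.

We use the following known facts. Here $G$ is supported in $[1/4,4]$, and $\mathcal K_G$ is the kernel of $G(L)$.

**(A)** [MS, Prop. 3] The control distance $\varrho$ is doubling, and the heat kernel has Gaussian bounds. The ball of radius $r$ about $(x_0,y_0)$ has measure $\sim r^d\max(r,|x_0|)^{d_2}$. On it, $|x-x_0|\lesssim r$ and $|y-y_0|\lesssim r(r+|x_0|)$. Schwartz functions of $L$ are bounded on every $L^p$ (see [MS, Prop. 11]).

**(B)** [MM, Prop. 3] If $M\ge0$ and $s>M+d/2$, then
$$\sup_{z'}\int(1+\varrho(z,z'))^M|\mathcal K_G(z,z')|\,dz\lesssim\|G\|_{W_2^s}.$$

**(C)** [MS, Prop. 10], and [MM, Lemma 11] summed dyadically: for $k\ge1$,
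$$\|\mathcal K_G((x,y),\cdot)\|_2\lesssim(1+|x|)^{-d_2/2}\|G\|_2,\qquad \|G(L)1_{T\le8/k}\|_{2\to\infty}\lesssim k^{-d_2/2}\|G\|_2.$$

**(D)** [MS, Lemma 8] $|h_i|\lesssim1$, and $h_i(t)^2\lesssim(2i+1)^{-1/2}$ if $t^2\le(2i+1)/2$.

**(E)** (Ladder relations.) Let $|\ell|\lesssim k$ and $|\eta|\sim1/k$. Then $x_jh^\eta_\ell$ is a combination of the $h^\eta_{\ell\pm e_j}$ with coefficients $O(k)$. Also $|\eta|\partial_{|\eta|}h_\ell^\eta$ is a combination of the $h^\eta_{\ell\pm2e_j}$, $1\le j\le n$, with coefficients $O(k)$ independent of $\eta$.

**(F)** [So] Put $\theta_0=1/(d+1)$ and $1/q_0=1/2-\theta_0$. Let $\tilde L\ge0$ be a self-adjoint second order elliptic operator on a compact $d$-manifold, and $\Pi_j=1_{[j,j+1)}(\tilde L^{1/2})$. Then $\|\Pi_j\|_{2\to q_0}\lesssim(1+j)^{d\theta_0-1/2}$.

For $k,\rho\ge1$ and $E\in[1/2,2]$, let $\mathcal E_{k,E}\subset L^2$ be the joint spectral subspace on which
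$$1/4\le L\le4,\qquad |L-E|\le4/k,\qquad T\le8/k,$$
and put
$$[v]_{\rho,E}^2=\rho^{-1}\|v\|_2^2+\rho\|(L-E)v\|_2^2 .$$

**Lemma 4.** *Let $u\in\mathcal E_{k,E}$, $\rho\ge1$, and let $\chi\in C_c^\infty(\mathbb R^n)$ be fixed. Then*
$$\|u\|_{L^2(|x|\le\rho)}\lesssim(\rho/k)^{1/2}\|u\|_2,\qquad [\chi(x/\rho)u]_{\rho,E}\lesssim(1+\rho/k)\,k^{-1/2}\|u\|_2 .$$

*Proof.* The operators $L_j=D_{x_j}^2+x_j^2T^2$ commute with each other and with $T$. So $u$ is an orthogonal sum of $n$ elements $u_j\in\mathcal E_{k,E}$, with $L_j\ge1/(4n)$ on $u_j$.

Consider $u_1$, and fix $\eta,\ell_2,\dots,\ell_n$. Only $O(1/(k|\eta|))$ values of $\ell_1$ occur, each with $(2\ell_1+1)|\eta|\sim1$. By (D), $|\eta|^{1/2}h_{\ell_1}(|\eta|^{1/2}x_1)^2\lesssim|\eta|$ for $|x_1|\le ck$. Cauchy–Schwarz and Plancherel give $\|u_1(x_1,\cdot)\|_2^2\lesssim k^{-1}\|u_1\|_2^2$ for these $x_1$. This proves the first bound when $\rho\le ck$. Otherwise it is trivial.

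For real $\phi=\phi(x)$, integration by parts gives
$$\|\phi\nabla_xu\|_2^2\lesssim\|\phi Lu\|_2\|\phi u\|_2+\|u\nabla\phi\|_2^2.$$
Since $Lu\in\mathcal E_{k,E}$, the first bound therefore also holds with $\nabla_xu$ on the left. The second bound follows from the Leibniz rule, because $(L-E)u\in\mathcal E_{k,E}$ has norm at most $4k^{-1}\|u\|_2$. ∎

**Lemma 5.** *If $1\le\rho\le a$ and $v\in\operatorname{dom}L$ is supported in $\{a/8\le|x|\le8a\}$, then $\|v\|_{q_0}\lesssim a^{-d_2\theta_0}[v]_{\rho,E}$.*

*Proof.* Suppose first that also $|y|\lesssim a^2$ on the support. Then $w(x,y)=v(ax,a^2y)$ is supported in a fixed compact set. Near this set $L$ agrees with a fixed elliptic operator $\tilde L=-\Delta_x-b(x)\Delta_y$, $b>0$, on a torus.

Put $\mu=a\sqrt E$, $W=a/\rho\in[1,a]$ and $\gamma=d\theta_0-\frac12\in(0,\frac12)$. Then
$$\sum_{j\ge0}\frac{(1+j)^{2\gamma}}{W+W^{-1}|j-\mu|^2}\lesssim a^{2\gamma}.$$
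So (F) and Cauchy–Schwarz give
$$\|w\|_{q_0}\lesssim a^\gamma\big(W^{1/2}\|w\|_2+W^{-1/2}a^{-1}\|(L-\mu^2)w\|_2\big).$$
Undoing the dilation, whose Jacobian is $a^{d+d_2}$, gives the claim.

In general, use a partition of unity $\phi_i(y)$ at scale $a^2$ and translation invariance in $y$. Since $a^2\|\nabla_yv\|_2^2\lesssim\langle Lv,v\rangle$, we have
$$\Big(\sum_i\|[L,\phi_i]v\|_2^2\Big)^{1/2}\lesssim\|\nabla_yv\|_2+a^{-2}\|v\|_2\lesssim a^{-1}\big(\|v\|_2+\|(L-E)v\|_2\big).$$
Hence $\sum_i[\phi_iv]_{\rho,E}^2\lesssim[v]_{\rho,E}^2$. The pieces can be summed because $q_0\ge2$. ∎

By (C) and Lemmas 4 and 5, every $u\in\mathcal E_{k,E}$ satisfies

$$\|u\|_\infty\lesssim k^{-\frac12-\frac{d_2}2}\|u\|_2,\qquad 
\|u\|_{L^{q_0}(\rho/2\le|x|\le2\rho)}\lesssim(1+\rho/k)\,k^{-\frac12}\rho^{-d_2\theta_0}\|u\|_2.\tag{2.1}$$

**Lemma 6.** *Let $1\le k\le\Lambda$ and fix $b\in C_c^\infty(0,\infty)$. Let $G$ be supported in $[1/4,4]$, with $|G^{(j)}|\le C_j\Lambda^{j+1}$ for all $j$. For every $M$, the kernel of $G(L)b(kT)$ is bounded by*
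$$C_M\Lambda^{n+1}\Big(1+\frac{|x|+|x'|}k+\frac{|y-y'|}{k\Lambda}\Big)^{-M}.$$

*Proof.* The kernel is a constant times
$$\sum_{|\ell|\lesssim k}\int e^{i(y-y')\cdot\eta}\,G((2|\ell|+n)|\eta|)\,b(k|\eta|)\,h_\ell^\eta(x)h^\eta_\ell(x')\,d\eta .$$
By (E), each $\eta$-derivative of the amplitude costs $O(k\Lambda)$, and each multiplication by $x_j$ or $x_j'$ costs $O(k)$. Integrate by parts and use $|h^\eta_\ell|\lesssim1$. ∎

## 3. Reduction of Theorem 1

In Sections 3–6 we put $\theta=1/N$ and $1/q=1/2-\theta$, unless stated otherwise. Note that $q\ge q_0$.

**Proposition 7.** *For each small $\varepsilon>0$ there is $\delta\in(0,\frac12)$ with the following property. If $\lambda\ge1$ and*
$$\operatorname{supp}F\subset[1-\delta,1+\delta],\qquad\|F^{(j)}\|_2\le C_j\lambda^{(1-\varepsilon)j}\quad(j\ge0),$$
*then $\|F(L)\|_{q\to q}\lesssim\lambda^{s_*(\theta)+C\varepsilon}$. Here $C$ depends only on $d$, and the implicit constant only on $d$, $\varepsilon$ and the $C_j$.*

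*Proof of Theorem 1.* For such $F$, (B) gives $\|F(L)\|_{\infty\to\infty}\lesssim\lambda^{d/2+\varepsilon}$. The function $s_*$ is affine on $[1/N,1/2]$, and $s_*(1/2)=d/2$. By interpolation and duality, the proposition extends to every $p$ in Theorem 1, with $\theta=|1/p-1/2|$. A partition of unity, dilations and a Littlewood–Paley decomposition of $F$ then give
$$\|F(L)\|_{p\to p}\lesssim\|F\|_{W_2^s},\qquad s>s_*(\theta),\tag{3.1}$$
for $F$ supported in any fixed compact subset of $(0,\infty)$.

The function $(1-r)^\kappa_+$ is locally in $W_2^s$ for $s<\kappa+\frac12$. So (3.1) and (A) give (BR).

For (M) we may assume $1<p<2$. We use [COSY, Prop. I.22] in the form [N, Prop. 4.1], with $p_0=1$. Its structural hypotheses are doubling, finite propagation speed and an $L^1\to L^2$ bound, all of which follow from (A). By dilation invariance, it yields (M) for $s>1/2$ provided that, for some $c>0$,
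$$\|G_j(\sqrt L)\|_{p\to p}\lesssim2^{-c|j|}\|G\|_{W_2^s}\qquad(j\in\mathbb Z).$$
Here $G$ is any even function supported in $\frac12\le|r|\le2$, and $G_j$ is its Littlewood–Paley piece of frequency $2^j$.

For $j\ge0$, cut $G_j$ off smoothly to $\frac14\le|r|\le4$ and apply (3.1) with an exponent between $s_*(\theta)$ and $s$. The remainder is an even Schwartz function with seminorms $O(2^{-j}\|G\|_2)$. For $j<0$, the function $G_j(2^{-j}\cdot)$ is even and Schwartz, with seminorms $O(2^j\|G\|_2)$. These terms are covered by (A). Since $s_*(\theta)\ge d/(d+1)>1/2$, (M) follows. ∎

We now begin the proof of Proposition 7. By (B), we may assume that $\lambda$ is a large power of $2$. We write $A\lessapprox B$ for $A\lesssim\lambda^{C\varepsilon}B$, with $C$ depending only on $d$. A term is *negligible* if it is $O_M(\lambda^{-M})$ for every $M$, times the $L^2$ norm of the input function if there is one.

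For boundedly overlapping intervals $I$ of length $\gtrsim1/\lambda$,
$$\sum_I\sup_I|F|^2\lesssim\lambda\|F\|_2^2+\lambda^{-1}\|F'\|_2^2\lesssim\lambda.\tag{3.2}$$

By (B) and Schur's test, the part of the kernel where $\varrho\ge\lambda$ is negligible. By doubling, it suffices to bound $\|1_BF(L)1_{2B}\|_{q\to q}$ for balls $B$ of radius $\lambda$. Let $a$ be the value of $|x|$ at the centre of $B$, and let $C_1$ be a large constant.

**Balls with $a\ge C_1\lambda$.** Let $u$ have spectrum in $|L-E|\le1/\lambda$. Apply Lemma 5 with $\rho=\lambda$ to $\chi(x/a)u$, where $\chi$ is an annular cutoff. This gives $\|1_Bu\|_{q_0}\lesssim a^{-d_2\theta_0}\lambda^{-1/2}\|u\|_2$.

By (3.2), Cauchy–Schwarz and orthogonality, $\|1_BF(L)\|_{2\to q_0}\lesssim a^{-d_2\theta_0}$. Interpolation with (C) gives $\|1_BF(L)\|_{2\to q}\lesssim a^{-d_2\theta}$. Since $|2B|\sim\lambda^da^{d_2}$, Hölder's inequality gives $\|1_BF(L)1_{2B}\|_{q\to q}\lesssim\lambda^{d\theta}$, as required.

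**Balls with $a<C_1\lambda$.** Fix an even function $\beta\in C_c^\infty(-4,4)$ equal to $1$ on $[-2,2]$. For dyadic $1\le k\le\lambda$ put
$$\beta_k(r)=\beta(kr)-\beta(2kr)\quad(k<\lambda),\qquad\beta_\lambda(r)=\beta(\lambda r),\qquad S_k=F(L)\beta_k(T).$$
Then $F(L)=\sum_kS_k$. Let
$$\Omega_k=\{|x|\le\lambda^\varepsilon k,\ |y|\le\lambda^{1+\varepsilon}k\},\qquad\text{so that }|\Omega_k|\lessapprox k^d\lambda^{d_2}.$$
After a translation in $y$, we have $2B\subset\Omega_\lambda$. For $k<\lambda$, Lemma 6 and a tiling of $\mathbb R^{d_2}$ by cubes of side $c\lambda^{1+\varepsilon}k$ give $\|S_k\|_{q\to q}\lesssim\|1_{\Omega_k}S_k1_{\Omega_k}\|_{q\to q}+1$.

So it remains to prove, for fixed $k$ and $\Omega=\Omega_k$, that
$$\|1_\Omega S_k1_\Omega\|_{q\to q}\lessapprox\lambda^{s_*(\theta)}.\tag{3.3}$$

## 4. Proof of (3.3) for $d_1=1$

Here $q=q_0$, $\theta=1/(d_2+2)$ and $1/q=d_2\theta/2$. We show that
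$$\|1_\Omega S_k\|_{2\to q}\lessapprox k^{-2d_2\theta/3}(\lambda/k)^{\theta/2}.\tag{4.1}$$
Multiplying by $|\Omega|^\theta$ then bounds the left side of (3.3) by
$$\lambda^{d_2\theta}k^{(1+\theta)/3}(\lambda/k)^{\theta/2}\le\lambda^{d_2\theta+(1+\theta)/3}=\lambda^{s_*(\theta)}.$$

**Step 1: one spectral window.** For $u\in\mathcal E_{k,E}$,
$$\|u\|_{L^q(|x|\le\lambda^\varepsilon k)}\lessapprox k^{-1/2-2d_2\theta/3}\|u\|_2.\tag{4.2}$$
On $|x|\ge k^{2/3}$ this follows by summing (2.1) over dyadic $\rho$. On $|x|\le\rho=k^{2/3}$, interpolate Lemma 4 with the $L^\infty$ bound in (2.1). This gives the factor $\rho^{1/q}k^{-1/2-d_2\theta}$, which is the one in (4.2).

For $k=\lambda$, (4.1) follows from (4.2) and (3.2). From now on let $k<\lambda$, so that $1/k\le T\le4/k$ on the range of $S_k$.

**Step 2: local energy in $y$.** Let $Q\subset\mathbb R^{d_2}$ be a cube of side $Y\ge k^2$, and let $\operatorname{supp}G\subset[1/2,2]$. Then
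$$\|1_{\mathbb R\times Q}\,G(L)\beta_k(T)\|_{2\to2}\lesssim(Y/k)^{1/2}\|G\|_2.\tag{4.3}$$

We estimate the adjoint, and may centre $Q$ at $0$. Let $f$ be supported in $\mathbb R\times Q$, let $f^\eta$ be its Fourier transform in $y$, and put $c_\ell(\eta)=\langle f^\eta,h_\ell^\eta\rangle$. By Plancherel and (E),
$$\sum_{\ell\lesssim k}\int_{1/k\le|\eta|\le4/k}\big(|c_\ell|^2+Y^{-2}|\nabla c_\ell|^2\big)\,d\eta\lesssim\|f\|_2^2 .$$
On each segment $\{r\omega:1/k\le r\le4/k\}$, $|\omega|=1$, we have
$$\sup_r|c_\ell|^2\lesssim Y\int\big(|c_\ell|^2+Y^{-2}|\partial_rc_\ell|^2\big)\,dr.$$
Also $\int|G((2\ell+1)r)\beta_k(r)|^2dr\lesssim k^{-1}\|G\|_2^2$, and this integral vanishes unless $2\ell+1\sim k$. Integrating in $\omega$ and summing in $\ell$ proves (4.3).

**Step 3: cubes of side $k^2$.** For a cube $Q$ write $\tilde Q=\{|x|\le\lambda^\varepsilon k\}\times Q$. If $Q$ has side $k^2$, then
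$$\|1_{\tilde Q}S_k\|_{2\to q}\lessapprox k^{-2d_2\theta/3}.\tag{4.4}$$

Split $[1/2,2]$ into intervals $I$ of length $1/(2k)$, and put $u_I=1_I(L)S_kg$. Choose smooth cutoffs such that $\Pi_I=G_I(L)b(kT)$ fixes $u_I$, has range in some $\mathcal E_{k,E}$, and satisfies Lemma 6 with $\Lambda=k$. On $\tilde Q$ we then have $u_I=\Pi_I(1_{\mathbb R\times\lambda^\varepsilon Q}\,u_I)$ up to a negligible error. By (4.2) and (4.3), up to such an error,
$$\|u_I\|_{L^q(\tilde Q)}\lessapprox k^{-2d_2\theta/3}\|F\|_{L^2(I)}\|1_I(L)g\|_2 .$$
Cauchy–Schwarz in $I$ gives (4.4).

**Step 4: summing the cubes.** If $d_2=1$, then $\Omega$ is covered by $\lessapprox\lambda/k$ such sets $\tilde Q$, and $1/q=\theta/2$. So (4.4) gives (4.1).

Let $d_2\ge2$ and $W=S_kS_k^*$. Write the kernel of $W$ in polar coordinates in $\eta$. The angular integral is the Fourier transform of surface measure, so it is $O((|y-y'|/k)^{-(d_2-1)/2})$. By Cauchy–Schwarz and (C), the remaining sum and integral, taken with absolute values, are $O(k^{-d_2})$.

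Let $Q,Q'$ be cubes of side $tk$ at distance $\sim tk$, where $k\le t\lessapprox\lambda$. Then $1_{\tilde Q}W1_{\tilde Q'}$ has $L^1\to L^\infty$ norm $O(k^{-d_2}t^{-(d_2-1)/2})$. By (4.3) its $L^2$ norm is $O(t)$. Interpolating, and using $d_2\ge2$,
$$\|1_{\tilde Q}W1_{\tilde Q'}\|_{q'\to q}\lesssim k^{-2d_2\theta}t^{\theta}\lessapprox k^{-4d_2\theta/3}(\lambda/k)^\theta .$$
By (4.4), the final bound also holds for equal or adjacent cubes of side $k^2$.

Make a Whitney decomposition in $(y,y')$, stopped at side $k^2$. There are $O(\log\lambda)$ scales, and at each scale every cube is paired with $O(1)$ others. Since $q'\le q$, the same bound holds for $1_\Omega W1_\Omega$. This is (4.1). ∎

## 5. A Loomis–Whitney inequality for currents

The next lemma adapts Guth's proof of the multilinear Kakeya inequality [G1]. See [Be] for a related use of the discrete Loomis–Whitney inequality, and [DP] for related inequalities for vector fields.

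Let $P_t$ be the Poisson kernel on $\mathbb R^n$. We use that $|\nabla P_t|\lesssim P_t/t$, and that $P_s*P_t=P_{s+t}\le2P_t$ for $s\le t$.

**Lemma 8.** *Let $2\le m\le n$ and $C_0,\gamma,\varepsilon>0$, and let $\delta>0$ be sufficiently small in terms of these. Let $w_1,\dots,w_m\in\mathbb R^n$ satisfy $|w_j|\le C_0$ and $|w_1\wedge\dots\wedge w_m|\ge\gamma$. Let $0\le\mu_j\in L^1(\mathbb R^n)$, and let $J_j$ be vector fields with $\operatorname{div}J_j\in L^1$ and*
$$|J_j-\mu_jw_j|\le C_0\delta\,\mu_j*P_{1/\delta}.$$
*Then for all $R\ge1$,*
$$\int\prod_{j=1}^m(\mu_j*P_{1/\delta})^{\frac1{m-1}}\lesssim_\delta R^\varepsilon\prod_{j=1}^m\big(R^{-1}\|\mu_j\|_1+\|\operatorname{div}J_j\|_1\big)^{\frac1{m-1}}.$$

*Proof.* Put
$$f_j=|\operatorname{div}J_j|,\qquad G_{j,t}=t^n(\mu_j/t+f_j)*P_t,\qquad \mathcal I(t)=t^{-n}\int\prod_jG_{j,t}^{1/(m-1)}.$$
Let $t\ge1/\delta$ and $t'=t/\delta$. We claim that $\mathcal I(t)\le A\,\mathcal I(t')$, with $A=A(n,C_0,\gamma)$ independent of $\delta$.

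The hypothesis gives
$$|w_j\cdot\nabla(\mu_j*P_t)|\le f_j*P_t+(C/t')\,\mu_j*P_t.$$
Apply Gronwall's inequality along a line in direction $w_j$, and average over a segment. Since also $f_j*P_t$ is essentially constant at scale $t$, we obtain
$$G_{j,t}(X)\lesssim t^{n-1}\int_{-t'}^{t'}\phi_j(X+sw_j)\,ds,\qquad\phi_j=(\mu_j/t'+f_j)*P_t.\tag{5.1}$$

Complete $w_1,\dots,w_m$ to a basis by orthonormal vectors orthogonal to them. Tile $\mathbb R^n$ by cells $c\in\mathbb Z^n$ spanned by $t$ times this basis. Let $\pi_j:\mathbb Z^n\to\mathbb Z^{n-1}$ forget the $j$th coordinate.

Fix $X_0$. Let $b_j(\pi_jc)$ be the integral of $\phi_j$ over the part of the column $\pi_j^{-1}(\pi_jc)$ that lies in $B(X_0,Ct')$. The function $G_{j,t}$ is essentially constant on cells. So averaging (5.1) over a cell $c$ meeting $B(X_0,t')$ gives $G_{j,t}\lesssim b_j(\pi_jc)$ on $c$. Moreover
$$\|b_j\|_{\ell^1}=\int_{B(X_0,Ct')}\phi_j\lesssim G_{j,t'}(X_0).$$

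Apply the discrete Loomis–Whitney inequality in the first $m$ coordinates. In the other coordinates use Hölder's inequality and $\ell^1\subset\ell^{m/(m-1)}$. This yields
$$t^{-n}\int_{B(X_0,t')}\prod_jG_{j,t}^{\frac1{m-1}}\lesssim\sum_c\prod_jb_j(\pi_jc)^{\frac1{m-1}}\le\prod_j\|b_j\|_{\ell^1}^{\frac1{m-1}}\lesssim\prod_jG_{j,t'}(X_0)^{\frac1{m-1}}.$$
Integration in $X_0$ proves the claim.

Iterate from $t=1/\delta$ until $t\ge R$. The loss is at most $A^{\log R/\log(1/\delta)}\le R^\varepsilon$, if $\delta$ is small. At the last scale, Hölder's and Young's inequalities give
$$\mathcal I(t)\le t^{-n}\prod_j\|G_{j,t}\|_{m/(m-1)}^{\frac1{m-1}}\lesssim\prod_j\big(\|\mu_j\|_1/t+\|f_j\|_1\big)^{\frac1{m-1}}.\qquad∎$$

## 6. Proof of (3.3) for $d_1\ge2$

Let $m=\lceil N/2\rceil$. From $4\le N\le4(n+1)/3\le2n$ we get
$$2\le m\le n,\qquad\frac1{2m}\le\theta\le\frac1m,\qquad(2n+2-m)\theta\ge1,\qquad n\theta\ge\frac12.\tag{6.1}$$
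In Lemma 12 we choose a large integer $K=K(\varepsilon)$, and then a small number $\delta\le K^{-2}$ that is a power of $K$.

### 6.1 Decomposition

Let $g$ be supported in $\Omega$. Take a smooth partition of unity $\phi_I$ adapted to intervals of length $2/k$. Keep the $O(k)$ indices with $F\phi_I\ne0$, and put
$$c_I=1+\sup|F\phi_I|,\qquad F_I=F\phi_I/c_I,\qquad u_I=F_I(L)\beta_k(T)g .$$
Choose $E_I\in\operatorname{supp}F_I$ and set $r_I=\sqrt{E_I}$. Then $u_I\in\mathcal E_{k,E_I}$ and $|r_I-1|\le\delta$.

Regard $u=(u_I)$ as an $\ell^2$-valued function. We have $\|u\|_2\lesssim\|g\|_2$, and (3.2) gives $|S_kg|\lesssim\lambda^{1/2}|u|$.

Cover $\{|x|\le\lambda^\varepsilon k\}$ by a dyadic partition of unity $\chi_\rho=\chi(x/\rho)$, where $\rho=2^jk^{2/3}\lesssim\lambda^\varepsilon k$ and $j\ge0$. The function $\chi$ is supported in $|x|\le2$ if $j=0$, and in $\frac12\le|x|\le2$ if $j\ge1$. It suffices to prove
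$$\|\chi_\rho u\|_q\lessapprox Z:=k^{-1/2-d_2\theta}|\Omega|^\theta\|g\|_q.\tag{6.2}$$
Indeed, the left side of (3.3) is then $\lessapprox\lambda^{1/2+d_2\theta}k^{n\theta-1/2}\le\lambda^{d\theta}$, by (6.1).

Fix $\rho$. Let $\alpha_0$ be the least integer power of $K$ with $\alpha_0\ge\lambda^\varepsilon\rho/k$.

Suppose first that $\alpha_0\ge\delta^2$, so that $k\lessapprox\rho$. Then $\|\chi_\rho u_I\|_q\lessapprox k^{-1/2-d_2\theta}\|u_I\|_2$. For $j\ge1$ this follows by interpolating the two bounds in (2.1). For $j=0$ we have $k\lessapprox1$, and the $L^2$ and $L^\infty$ bounds suffice. The inequalities of Minkowski and Hölder now give (6.2).

From now on assume $\alpha_0<\delta^2$. In particular $\rho\le k$. We repeatedly use that $\rho\ge k^{2/3}$ implies
$$1/k\le1/\rho\le(\rho/k)^2\le\lambda^{-2\varepsilon}\alpha_0^2.\tag{6.3}$$

For $\alpha\le1$ a power of $K$, divide the faces of $[-1,1]^n$ into cubes of side $\alpha$. Their radial projections to $S^{n-1}$ are called *$\alpha$-caps*. Take a smooth partition of unity $\psi_\sigma$ indexed by the $\alpha_0$-caps, with $\psi_\sigma$ adapted to the $\alpha_0$-neighbourhood of $\sigma$. For a larger cap $\sigma$, let $\psi_\sigma$ be the sum over the $\alpha_0$-caps it contains. Define
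$$\Psi_{\sigma,I}(\xi)=\psi_\sigma\Big(\frac\xi{|\xi|}\Big)\beta\Big(\frac{|\xi|-r_I}{\alpha_0^2}\Big),\qquad v_{\sigma,I}=\Psi_{\sigma,I}(D_x)(\chi_\rho u_I),\qquad a_\sigma^2=\sum_I[v_{\sigma,I}]_{\rho,E_I}^2,$$
and $v_\sigma=(v_{\sigma,I})_I$. Note that $|\partial^\gamma\Psi_{\sigma,I}|\lesssim\alpha_0^{-2|\gamma|}$.

### 6.2 Three linear estimates

**Lemma 9.** *With the sum taken over all $\alpha_0$-caps, $\chi_\rho u-\sum_\sigma v_\sigma$ is negligible in $L^q$.*

*Proof.* For $w\in\mathcal E_{k,E}$,
$$(-\Delta_x-E)(\chi_\rho w)=\chi_\rho(L-E)w-|x|^2\chi_\rho T^2w-2\operatorname{div}_x(w\nabla\chi_\rho)+w\Delta\chi_\rho .$$
By (6.3), this is $(\rho/k)^2$ times a sum of terms $\partial_x^\gamma(\tilde\chi(x/\rho)\tilde w)$. Here $|\gamma|\le1$, $\tilde\chi\in C_c^\infty$, $\tilde w\in\mathcal E_{k,E}$ and $\|\tilde w\|_2\lesssim\|w\|_2$.

Iterate $M$ times and divide by $(|D_x|+r_I)^M$. We get
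$$\|(|D_x|-r_I)^M(\chi_\rho u_I)\|_2\lesssim_M(\lambda^{-2\varepsilon}\alpha_0^2)^M\|u_I\|_2 .$$
So the part with $\big||\xi|-r_I\big|\ge\alpha_0^2$ is negligible in every $L^2$ Sobolev norm, since the $y$-frequencies are bounded. Sobolev embedding finishes the proof. ∎

**Lemma 10.** *For $\alpha_0\le\alpha\le\delta$, summing over the $\alpha$-caps,*
$$\Big(\sum_\sigma a_\sigma^q\Big)^{1/q}\lessapprox k^{-1/2}\big(\alpha^{n-1}|\Omega|\big)^\theta\|g\|_q .$$

*Proof.* Each $a_\sigma$ is a Hilbert norm of a linear function of $g$. By interpolation it suffices to prove
$$\sum_\sigma a_\sigma^2\lesssim k^{-1}\|g\|_2^2,\qquad\max_\sigma a_\sigma\lessapprox k^{-1/2}(\alpha^{n-1}|\Omega|)^{1/2}\|g\|_\infty.\tag{6.4}$$

For $\Psi=\Psi_{\sigma,I}$ we have
$$[L,\Psi(D_x)]=T^2\big(2i(\nabla\Psi)(D_x)\cdot x-(\Delta\Psi)(D_x)\big).$$
The supports of these symbols overlap boundedly as $\sigma$ varies. So, with $w=\chi_\rho u_I$, (6.3) gives
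$$\Big(\sum_\sigma\|[L,\Psi_{\sigma,I}(D_x)]w\|_2^2\Big)^{1/2}\lesssim k^{-2}(\rho\alpha_0^{-2}+\alpha_0^{-4})\|w\|_2\lesssim\rho^{-1}\|w\|_2 .$$
Hence $\sum_\sigma a_\sigma^2\lesssim\sum_I[\chi_\rho u_I]^2_{\rho,E_I}$. Lemma 4 gives the first bound in (6.4).

For the second bound, rotate so that $e_1\in\sigma$, and write $x=(x_1,x')$. Let $U=\{|x'|\le\lambda^{2\varepsilon}\alpha k\}$. Then $|U\cap\Omega|\lessapprox\alpha^{n-1}|\Omega|$, so the first bound handles $1_Ug$. We show that $1_{U^c}g$ contributes negligibly.

For $j\ge2$,
$$e^{isH_\eta}x_je^{-isH_\eta}=\cos(2s|\eta|)\,x_j+|\eta|^{-1}\sin(2s|\eta|)\,D_{x_j}.$$
If $|s|\le\lambda^{1+\varepsilon}$ and $\beta_k(|\eta|)\neq0$, the last coefficient is $O(\lambda^\varepsilon k)$. To see this, use $|\eta|\ge1/k$ when $k<\lambda$, and $|\sin t|\le|t|$ when $k=\lambda$. Also $|\xi_j|\lesssim\alpha$ on $\operatorname{supp}\Psi$. Therefore
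$$\|x_j^Me^{-isL}\beta_k(T)\chi_\rho\Psi(D_x)\|_{2\to2}\lesssim_M\big(\rho+\lambda^\varepsilon k(\alpha+\rho^{-1})\big)^M\lesssim_M(\lambda^\varepsilon\alpha k)^M .$$

The Fourier transform of $F_I$ is bounded, and has negligible $L^1$ norm on $|s|>\lambda^{1+\varepsilon}$. By Fourier inversion and duality, $\Psi(D_x)\chi_\rho F_I(L)\beta_k(T)1_{U^c}$ is negligible on $L^2$.

Let $v$ be the image of $g$ under this operator. It has bounded frequencies and $\|(1+|x|)^4v\|_2\lesssim\lambda^C\|g\|_2$, so $\|(L-E_I)^2v\|_2\lesssim\lambda^C\|g\|_2$. Since $\|(L-E_I)v\|_2^2\le\|v\|_2\|(L-E_I)^2v\|_2$, the norm $[v]_{\rho,E_I}$ is negligible too. ∎

**Lemma 11.** *For an $\alpha_0$-cap $\sigma$, up to a negligible error,*
$$\|v_\sigma\|_q\lessapprox k^{-d_2\theta}\alpha_0^{(n+1)\theta-1}a_\sigma .$$

*Proof.* By Minkowski's inequality we may treat one component $v=v_{\sigma,I}$. Its Fourier support lies in a box of volume $\lesssim\alpha_0^{n+1}k^{-d_2}$.

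If $\rho=k^{2/3}$, then $\|v\|_2\le\rho^{1/2}[v]_{\rho,E_I}$ and $\rho^{1/2}\lessapprox1/\alpha_0$. Bernstein's inequality from $L^2$ to $L^q$ gives the claim.

Otherwise $\chi$ is annular. The kernel of $\Psi_{\sigma,I}(D_x)$ is $O_M((1+\alpha_0^2|x|)^{-M})$, and $\alpha_0^2\rho\ge\lambda^{2\varepsilon}$. So cutting $v$ off smoothly to $\rho/8\le|x|\le8\rho$ changes it negligibly, both in $L^{q_0}$ and in $[\,\cdot\,]_{\rho,E_I}$. Up to this error, Lemma 5 gives
$$\|v\|_{q_0}\lesssim\rho^{-d_2\theta_0}[v]_{\rho,E_I}\lessapprox k^{-d_2\theta_0}\alpha_0^{(n+1)\theta_0-1}[v]_{\rho,E_I},$$
because $(n+1+d_2)\theta_0=1$. Now apply Bernstein's inequality from $L^{q_0}$ to $L^q$. ∎

### 6.3 The broad–narrow step

**Lemma 12.** *The constants $K,\delta$ can be chosen so that, for every $\alpha$-cap $\sigma$ with $\alpha_0/\delta\le\alpha\le\delta$,*
$$\|v_\sigma\|_q\le K^{(m-2)\theta+\varepsilon}\Big(\sum_{\tau\subset\sigma}\|v_\tau\|_q^q\Big)^{1/q}+C_\varepsilon\lambda^\varepsilon k^{-d_2\theta}\alpha^{(n+1)\theta-1}\Big(\sum_{\nu\subset\sigma}a_\nu^q\Big)^{1/q}.$$
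*Here $\tau$ ranges over $(\alpha/K)$-caps and $\nu$ over $\delta\alpha$-caps.*

*Proof.* Rotate so that $e_1\in\sigma$. Put $X=(\alpha^2x_1,\alpha x')$ and $V_{\nu,I}(X,y)=e^{-ir_Ix_1}v_{\nu,I}(x,y)$. Define $V_\tau$ and $V_\sigma$ in the same way.

In each $\nu$ choose a point, and denote its last $n-1$ coordinates by $\alpha z_\nu$. Then $|z_\nu|\lesssim1$. We have $|r_I-1|\le\delta$, $\alpha\le\delta$ and $\alpha_0\le\delta\alpha$. Hence the $X$-Fourier support of $V_\nu$ lies within $C_n\delta$ of the point $\Xi_\nu=(-|z_\nu|^2/2,\,z_\nu)$ of the paraboloid.

Tile $\mathbb R^n$ by cubes $Q$ of side $K^2$. For a pair $(Q,y)$, call $\nu$ *significant* if
$$\|V_\nu(\cdot,y)\|_{L^q(Q)}\ge\delta^n\|V_\sigma(\cdot,y)\|_{L^q(Q)}.$$
Call $(Q,y)$ *narrow* if the points $z_\nu$ with $\nu$ significant all lie within $1/K$ of one affine $(m-2)$-plane. Otherwise call it *broad*.

*Narrow pairs.* Let $\mathcal T$ be the set of caps $\tau$ that contain a significant $\nu$. Then $\#\mathcal T\lesssim K^{m-2}$. There are only $\delta^{1-n}$ caps $\nu$, so
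$$\|V_\sigma(\cdot,y)\|_{L^q(Q)}\le2\Big\|\sum_{\tau\in\mathcal T}\varphi_QV_\tau(\cdot,y)\Big\|_q .$$
Here $\varphi_Q$ is a Schwartz function with $|\varphi_Q|\ge1$ on $Q$ and Fourier support in $B(0,K^{-2})$, chosen so that $\sum_Q|\varphi_Q|^q\lesssim1$.

We use the decoupling theorem [BD]. Suppose that functions $f_\tau$ on $\mathbb R^{m-1}$ have Fourier supports in the $O(K^{-2})$-neighbourhoods of boundedly overlapping $O(1/K)$-caps on a bounded piece of the paraboloid. Then, for $2\le q\le2m/(m-2)$,
$$\Big\|\sum f_\tau\Big\|_q\le C(\varepsilon)K^{\varepsilon/2}\Big(\sum\|f_\tau\|_q^2\Big)^{1/2}.$$
Our $q$ is in this range by (6.1). Khintchine's inequality extends the theorem to $\ell^2$-valued functions. For $m=2$ there are $O(1)$ terms, and the triangle inequality replaces it.

An affine symmetry of the paraboloid moves our plane to $\mathbb R^{m-2}\times\{0\}$. The projections to $\mathbb R^{m-1}$ of the Fourier supports of the $\varphi_QV_\tau$, $\tau\in\mathcal T$, then have the required form. Decouple on each slice, and apply the inequalities of Minkowski and Hölder:
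$$\|V_\sigma(\cdot,y)\|_{L^q(Q)}\le C(\varepsilon)K^{(m-2)\theta+\varepsilon/2}\Big(\sum_\tau\|\varphi_QV_\tau(\cdot,y)\|_q^q\Big)^{1/q}.$$
The constant is independent of $K$ and $\delta$. Sum the $q$th powers in $Q$ and integrate in $y$. For $K$ large, this gives the first term of the lemma.

*Broad pairs.* Choose significant $\nu_1,\dots,\nu_m$ successively, with each $z_{\nu_j}$ at distance more than $1/K$ from the affine span of the previous ones. The vectors $w_j=(1,z_{\nu_j})$ then satisfy $|w_1\wedge\dots\wedge w_m|\ge K^{1-m}$.

By Hölder's inequality in $y$, the broad pairs contribute to $\|V_\sigma\|_q^q$ at most $C_\delta$ times the maximum, over all tuples with this transversality, of
$$\mathcal B=\sum_Q\prod_{j=1}^m\|V_{\nu_j}\|_{L^q(Q\times\mathbb R^{d_2})}^{q/m}.$$

Let $\mathcal H=\ell^2_I(L^2_y)$ and $\mu_j(X)=\|V_{\nu_j}(X,\cdot)\|_{\mathcal H}^2$. The Fourier support condition gives, with a dimensional constant,
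$$\mu_j+\delta^{-2}\|(D_X-\Xi_{\nu_j})V_{\nu_j}\|_{\mathcal H}^2\lesssim\mu_j*P_{1/\delta}.\tag{6.5}$$
Bernstein's inequality in $y$ gives $\|V_{\nu_j}(X,\cdot)\|_q\lesssim k^{-d_2\theta}\mu_j(X)^{1/2}$. The right side of (6.5) is essentially constant on each $Q$. Also $q/(2m)\ge1/(m-1)$ by (6.1). The inclusion of $\ell^r$ spaces therefore gives
$$\mathcal B\lesssim_K k^{-d_2\theta q}\Big(\int\prod_j(\mu_j*P_{1/\delta})^{\frac1{m-1}}\,dX\Big)^{\frac{q(m-1)}{2m}}.\tag{6.6}$$

With $v=v_{\nu_j}$ and $V=V_{\nu_j}$, define the current
$$J_j=\operatorname{Re}\big(\langle D_{x_1}v,v\rangle_{\mathcal H},\ \alpha^{-1}\langle D_{x'}v,v\rangle_{\mathcal H}\big)
=\operatorname{Re}\big(\langle(\mathbf r+\alpha^2D_{X_1})V,V\rangle_{\mathcal H},\ \langle D_{X'}V,V\rangle_{\mathcal H}\big),$$
where $\mathbf r=\operatorname{diag}(r_I)$. By (6.5), $|J_j-\mu_jw_j|\le C_0\delta\,\mu_j*P_{1/\delta}$, with $C_0=C_0(n)$.

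For fixed $x$, the operator $|x|^2T^2-\mathbf r^2$ is symmetric on $\mathcal H$. Consequently
$$\operatorname{div}_XJ_j=\alpha^{-2}\operatorname{Im}\langle\Delta_xv,v\rangle_{\mathcal H}=-\alpha^{-2}\operatorname{Im}\langle(L-\mathbf r^2)v,v\rangle_{\mathcal H}.$$
Put $R=\alpha^2\rho\in[1,\lambda]$. Since $dX=\alpha^{n+1}dx$, we get
$$R^{-1}\|\mu_j\|_1+\|\operatorname{div}J_j\|_1\lesssim\alpha^{n-1}a_{\nu_j}^2 .$$

Choose $\delta$ so small that Lemma 8 applies with $\gamma=K^{1-m}$. Then (6.6) gives
$$\mathcal B^{1/q}\lesssim\lambda^\varepsilon k^{-d_2\theta}\alpha^{(n-1)/2}\max_\nu a_\nu.$$
Returning to the variable $x$ multiplies $L^q$ norms by $\alpha^{-(n+1)/q}$. Since $\frac{n-1}2-\frac{n+1}q=(n+1)\theta-1$, we obtain the second term of the lemma. ∎

### 6.4 Conclusion

Let $A(\alpha)=(\sum_\sigma\|v_\sigma\|_q^q)^{1/q}$, summed over the $\alpha$-caps. Lemmas 10–12 give
$$A(\alpha)\le K^{(m-2)\theta+\varepsilon}A(\alpha/K)+C_\varepsilon\lambda^{C\varepsilon}\alpha^{2n\theta-1}Z\qquad(\alpha_0/\delta\le\alpha\le\delta)$$
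and
$$A(\alpha_0/\delta)\lesssim A(\alpha_0)\lessapprox\alpha_0^{2n\theta-1}Z.$$
Iterate over the $O(\log\lambda)$ scales. By (6.1) and $\alpha_0\ge1/\lambda$,
$$A(\delta)\lessapprox\sum_{\alpha_0\le\alpha\le\delta}\alpha^{(2n+2-m)\theta-1-\varepsilon}Z\lessapprox Z .$$
There are $O_\delta(1)$ caps of size $\delta$, so Lemma 9 yields (6.2). This completes the proofs of Proposition 7 and Theorem 1. ∎

## 7. Lower bounds: proofs of Theorems 2 and 3

By duality let $p\le2$, and put $\theta=1/p-1/2$. Fix nonnegative bump functions $\varphi$ on $\mathbb R$ and $b$ on $\mathbb R^{d_2}$. We take them supported in sufficiently small neighbourhoods of $1$ and $0$ respectively, with $\varphi(1)b(0)>0$. Put
$$\zeta(r)=\int\varphi(t)e^{-itr}dt,\qquad\check b(y)=\int b(\omega)e^{iy\cdot\omega}d\omega,\qquad U_{\lambda,E}=\zeta(\lambda(L-E)),$$
where $\lambda$ is large and $E$ is near $1$.

If (M) holds, or if (BR) holds with $\kappa=s-\frac12$, then
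$$\|U_{\lambda,E}\|_{p\to p}\lesssim\lambda^{s-1/2}.\tag{7.1}$$
For (M) this is immediate. For (BR), let $\zeta_\kappa(r)=\int\varphi(t)(it)^{\kappa+1}e^{-itr}dt$, which is a Schwartz function. Then (7.1) follows from the fractional integration formula
$$U_{\lambda,E}=\frac{\lambda^{\kappa+1}}{\Gamma(\kappa+1)}\int_0^\infty\zeta_\kappa(\lambda(r-E))\,r^\kappa(1-L/r)_+^\kappa\,dr .$$

Put $\mathsf c=\cos(2t|\omega|)$ and $\mathsf s=\sin(2t|\omega|)/|\omega|$. These are smooth in $(t,\omega)$, and $\mathsf s$ is close to $2$ on the support of $\varphi(t)b(\omega)$. By Mehler's formula, in each coordinate of $x$ the operator $e^{-i\lambda tH_{\omega/\lambda}}$ has the kernel
$$(2\pi i\lambda\mathsf s)^{-1/2}\exp\Big(i\,\frac{\mathsf c(x^2+z^2)-2xz}{2\lambda\mathsf s}\Big).\tag{7.2}$$
We also have
$$\frac{\mathsf c}{2\mathsf s}=\frac1{4t}-\frac{t|\omega|^2}3+O(|\omega|^4),\qquad\partial_t\frac{\mathsf c}{2\mathsf s}=-\frac1{\mathsf s^2}.\tag{7.3}$$
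In particular, the Hessian of $\mathsf c/(2\mathsf s)$ at $(t,\omega)=(1,0)$ is nondegenerate.

### 7.1 The new necessary condition

Write $x=(x_1,x')$ and take
$$f(x,y)=e^{ix_1}\phi(\lambda^{-2/3}x_1)\,e^{-\lambda^{-2/3}|x'|^2/2}\,\check b(y/\lambda),\qquad0\ne\phi\in C_c^\infty(\mathbb R).$$
Then $\|f\|_r\sim V^{1/r}$, where $V=\lambda^{(n+1)/3+d_2}$. Direct differentiation gives $\|(L-1)f\|_2\lesssim\lambda^{-2/3}\|f\|_2$. So at least half of the spectral mass of $f$ lies within $C\lambda^{-2/3}$ of $1$, and
$$\int_{|E-1|\le2C\lambda^{-2/3}}\|U_{\lambda,E}f\|_2^2\,dE\gtrsim\lambda^{-1}V .$$
Hence there is $E=1+O(\lambda^{-2/3})$ such that $u=U_{\lambda,E}f$ satisfies
$$\|u\|_2\gtrsim\lambda^{-1/6}V^{1/2}.\tag{7.4}$$

We claim that
$$\|u\|_\infty\lesssim\lambda^{-1/6}\lambda^{-(n/3+d_2)/2}.\tag{7.5}$$

The operator $e^{-i\lambda tH_{\omega/\lambda}}$, acting in $x'$, maps the Gaussian to
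$$\mathcal G=\mathsf q^{-(n-1)/2}\exp\Big(\frac{i\mathsf p}{2\mathsf q}|x'|^2\Big),\qquad\mathsf q=\mathsf c+i\lambda^{1/3}\mathsf s,\quad\mathsf p=-\lambda^{-1}|\omega|^2\mathsf s+i\lambda^{-2/3}\mathsf c .$$
Here $|\mathsf q|\sim\lambda^{1/3}$ and $\operatorname{Im}(\mathsf p/\mathsf q)=\lambda^{-2/3}|\mathsf q|^{-2}\sim\lambda^{-4/3}$. All $(t,\omega)$-derivatives of $\mathsf p/\mathsf q$ are $O(\lambda^{-1})$. So, uniformly in $x'$,
$$|\partial_{t,\omega}^\gamma\mathcal G|\lesssim\lambda^{-(n-1)/6}\lambda^{|\gamma|/3}.\tag{7.6}$$

Put $x_1=\lambda X$, $y=\lambda^2Y$ and $z=\lambda Z$. By (7.2),
$$u=\int e^{iz}\phi(\lambda^{-2/3}z)\iint e^{i\lambda\Phi}\,\frac{\varphi(t)b(\omega)\,\mathcal G}{(2\pi i\lambda\mathsf s)^{1/2}}\,dt\,d\omega\,dz,$$
where
$$\Phi=Et+Y\cdot\omega+\frac{\mathsf c(X^2+Z^2)-2XZ}{2\mathsf s},\qquad Z=O(\lambda^{-1/3}).$$

If $|X|\notin[1,3]$, then $|\partial_t\Phi|\gtrsim1+X^2$ by (7.3), and the higher $t$-derivatives of $\Phi$ are $O(1+X^2)$. Each integration by parts in $t$ gains $\lambda^{-2/3}$, so (7.5) holds there.

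If $1\le|X|\le3$, the Hessian of $\Phi$ in $(t,\omega)$ is close to $X^2\operatorname{diag}(\frac12,-\frac23,\dots,-\frac23)$. So $\nabla\Phi$ is bi-Lipschitz near the support, and all derivatives of $\Phi$ of order at least two are bounded.

Use a smooth partition of unity at scale $\lambda^{-1/2}$ in $(t,\omega)$, and integrate by parts. By (7.6), the piece centred at $w$ contributes to the inner integral at most
$$C_M\lambda^{-1/2-(n-1)/6-(d_2+1)/2}\big(1+\lambda^{1/2}|\nabla\Phi(w)|\big)^{-M}.$$
The last factors have a bounded sum over the pieces, because $\nabla\Phi$ is bi-Lipschitz. The $z$-integration contributes a factor $O(\lambda^{2/3})$. This proves (7.5).

From (7.4), (7.5) and Hölder's inequality,
$$\|u\|_p\ge\|u\|_2^{2/p}\|u\|_\infty^{-2\theta}\gtrsim\lambda^{(n/3+d_2)\theta-1/6}\|f\|_p .$$
Comparison with (7.1) gives $s\ge(n/3+d_2)\theta+\frac13$.

### 7.2 The Euclidean condition and restriction

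Now take $E=1$ and $f=\phi(x)\check b(y/\lambda)$, where $\phi$ is supported in $B(0,R)\subset\mathbb R^n$ and $\lambda\ge R^2$. By (7.2), the value of $U_{\lambda,1}f$ at $(\lambda X,\lambda^2Y)$ is
$$\int\phi(z)\iint e^{i\lambda(t+Y\cdot\omega+\mathsf c|X|^2/(2\mathsf s))}\,\frac{\varphi(t)b(\omega)}{(2\pi i\lambda\mathsf s)^{n/2}}\,e^{-iX\cdot z/\mathsf s+i\mathsf c|z|^2/(2\lambda\mathsf s)}\,dt\,d\omega\,dz .$$

Let $(|X|,Y)$ lie in a small fixed neighbourhood of $(2,0)$. By (7.3), the phase multiplying $\lambda$ has a unique critical point on the support. It is nondegenerate and close to $(1,0)$, and $\mathsf s=|X|$ there. The derivatives of order $j$ of the amplitude are $O(\lambda^{-n/2}R^j)$. Stationary phase gives
$$|U_{\lambda,1}f(\lambda X,\lambda^2Y)|\ge\lambda^{-(d+1)/2}\big(c\,|\hat\phi(X/|X|)|-CR^C\lambda^{-1}\|\phi\|_1\big).$$

Take $L^p$ norms over this region, and use $\|f\|_p\sim\lambda^{d_2/p}\|\phi\|_p$. For a dimensional constant $C'\ge2$ we obtain
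$$\|\hat\phi\|_{L^p(S^{n-1})}\lesssim\big(\lambda^{1/2-d\theta}\|U_{\lambda,1}\|_{p\to p}+R^{C'}\lambda^{-1}\big)\|\phi\|_p.\tag{7.7}$$

Fix $\phi$ with nonzero left side, and let $\lambda\to\infty$. Then (7.1) forces $s\ge d\theta$. Together with §7.1 this proves Theorem 2.

Finally, take $\lambda\sim R^{C'}$ in (7.7), and apply (7.1) with $s$ arbitrarily close to $d\theta$. This proves Theorem 3. ∎
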